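\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\bA}{\mathbf A}

\title{Steiner systems and almost Steiner systems\\ of polynomial order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n>k>t\ge2$. An almost Steiner system is a family of $k$-subsets of an $n$-set that covers each $t$-subset once or twice. Ferber, Hod, Krivelevich and Sudakov constructed such families for fixed $k$ and $t$ and large $n$. Keevash proved that Steiner systems exist for large $n$ under the divisibility conditions, and the best known bound on $n$ is exponential in a power of $k$.

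We prove that $n\ge k^{C}$ suffices for both statements, where $C$ depends only on $t$. When divisibility fails, the number of $t$-sets that we cover twice is the least possible up to a factor polynomial in $k$. A polynomial bound on $n$ is necessary.
\end{abstract}

\section{Introduction}

Fix integers $n>k>t\ge2$ and a set $\Lambda$ of nonnegative integers. A family of $k$-subsets (\emph{blocks}) of an $n$-set is a \emph{$t$-$(n,k,\Lambda)$-design} if the number of blocks through each $t$-set lies in $\Lambda$. For $\Lambda=\{1\}$ this is a \emph{Steiner system}, and for $\Lambda=\{1,2\}$ an \emph{almost Steiner system}. Counting the blocks through an $i$-set shows that a Steiner system must satisfy
\begin{equation}\label{eq:div}
\binom{k-i}{t-i}\ \Big|\ \binom{n-i}{t-i}\qquad(0\le i<t).
\end{equation}

For fixed $k$ and large $n$, Wilson~\cite{W75} proved that \eqref{eq:div} is sufficient when $t=2$. R\"odl~\cite{Ro} found, for every $t$, partial Steiner systems that miss only $o(n^t)$ of the $t$-sets. His method is the starting point of the following result.

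\begin{thm}[Ferber, Hod, Krivelevich and Sudakov~\cite{FHKS}]\label{thm:fhks}
If $k>t\ge2$ are fixed and $n$ is large, then some $t$-$(n,k,\{1,2\})$-design has $(1+o(1))\binom nt/\binom kt$ blocks.
\end{thm}

Soon afterwards Keevash~\cite{K14} proved that \eqref{eq:div} is sufficient for all fixed $k>t$ and large $n$. Other proofs are due to Glock, K\"uhn, Lo and Osthus~\cite{GKLO}, Delcourt and Postle~\cite{DP}, and Keevash~\cite{K24}. Without assuming \eqref{eq:div}, one can leave only $O_k(n^{t-1})$ of the $t$-sets uncovered~\cite{GKLO}. For $t=2$, optimal packings and coverings are known up to $O_k(1)$ blocks~\cite{CCLW}.

In all these results $n$ is very large compared with $k$. The best general bound we know is that of~\cite{K24}, which requires $n\ge\exp(O_t(k^{3t+1}\log k))$, so that $k$ is at most a small power of $\log n$. Kuperberg, Lovett and Peled~\cite{KLP} allow any $k$, but their designs cover each $t$-set many times. We show that $k$ may be a power of $n$.

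\begin{thm}\label{thm:main}
For every $t\ge2$ there is a constant $C$ such that a $t$-$(n,k,\{1,2\})$-design exists for all $k>t$ and all $n\ge k^C$. More precisely, for these parameters:
\begin{enumerate}[label=(\roman*)]
\item if \eqref{eq:div} holds, then there is a Steiner system;
\item if $s$ is the largest $i$ for which \eqref{eq:div} fails, then there is a $t$-$(n,k,\{1,2\})$-design that covers at most $k^{C/2}n^s$ of the $t$-sets twice.
\end{enumerate}
\end{thm}

In particular there are $(1+O(n^{-1/2}))\binom nt/\binom kt$ blocks. To our knowledge, a polynomial bound in (i) is new even for $t=2$. The factor $n^s$ in (ii) is optimal. Indeed, in any covering each $s$-set lies in a $t$-set that is covered more than once, so there are at least $\binom ns/\binom ts$ such $t$-sets. The polynomial form of the threshold is optimal too.

\begin{prop}\label{prop:lower}
If $n\ge10k$ and a $t$-$(n,k,\{1,2\})$-design exists, then $k\le3\sqrt n+t$.
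\end{prop}

We do not determine the best exponent. It is at least $2$, while our $C$ is large and grows with $t$. Whether $n\ge C(t)k^2$ suffices remains open.

\section{Preliminaries}

A \emph{$t$-vector} is an integer combination of $t$-sets. We regard $t$-graphs as $t$-vectors, and write $K_n$ for the complete one. The \emph{link} $J(A)$ of a set $A$ is the vector $B\mapsto J_{A\cup B}$ on the $(t-|A|)$-sets disjoint from $A$. If $\Phi$ is an integer combination of sets, $\partial\Phi$ is obtained by replacing each set with the sum of its $t$-subsets. The \emph{load} of $\Phi$ on a set $f$ is $\sum_{Q\supseteq f}|\Phi_Q|$. A $j$-vector on $n$ vertices is \emph{$\theta$-bounded} if its load on each $(j-1)$-set is at most $\theta n$.

We call $J$ \emph{decomposable} if $J=\partial\Phi$ for a nonnegative integer combination $\Phi$ of $k$-sets. We call it \emph{divisible} (or $k$-divisible) if the entries of $J(A)$ sum to a multiple of $\binom{k-|A|}{t-|A|}$ whenever $|A|<t$. The divisible vectors form a group that contains $\partial Q$ for every $k$-set $Q$, and their links are $(k-|A|)$-divisible. Put
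\[
\kappa=\prod_{i<t}\binom{k-i}{t-i}\le k^{t^2}.
\]
Then $\kappa J$ is always divisible, and $K_m$ is divisible if $m\equiv k\pmod{t!\,\kappa}$.

Given a partition of the vertices, a set is \emph{transversal} if it meets each part at most once. The $t$-graph $K_m(N)$ consists of the transversal $t$-sets for $m$ parts of size $N$. Implicit constants never depend on $k$ or $n$. An event holds \emph{whp} if its failure probability is $n^{-\omega(1)}$.

\paragraph{Polynomials and primes.}
Let $q\ge k$ be prime and fix $k$ points of $\F_q$. By interpolation, the graphs over these points of the polynomials of degree less than $t$ decompose $K_k(q)$. So do the graphs of the monic polynomials of degree $t$. Hence the $q$-fold blow-up of a $t$-graph with at most $q$ vertices splits into $q^t$ copies of that $t$-graph. For large $x$ there is a prime in $[x,x+x^{2/3}]$~\cite{In}.

\paragraph{Integral decompositions.}
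Graver and Jurkat~\cite{GJ} and Wilson~\cite{W73} proved that on at least $k+t$ vertices, every divisible $t$-vector equals $\partial\Phi$ for an integer combination $\Phi$ of $k$-sets. We need a partite version.

\begin{lem}\label{lem:partite}
If there are at least $k+t$ nonempty parts, then every divisible combination $J$ of transversal $t$-sets equals $\partial\Phi$ for an integer combination $\Phi$ of transversal $k$-sets.
\end{lem}
\begin{proof}
Use induction on $t$, the case $t=0$ being trivial. Let $v\ne w$ lie in one part. By induction $J(v)$ has an integral decomposition $\Psi$ into transversal $(k-1)$-sets of the other parts. Let $v*\Psi$ be obtained by adding $v$ to each of these sets. Subtracting $\partial(v*\Psi-w*\Psi)$ moves the link of $v$ to $w$ and changes nothing else. Delete $v$ and repeat until each part is a single vertex, then apply the cited theorem.
\end{proof}

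On $k+t$ vertices the matrix $\bA$ of $\partial$ is square. After complementing the $k$-sets, it is the adjacency matrix of a Kneser graph. Its eigenvalues are $(-1)^i\binom{k-i}{t-i}$ for $0\le i\le t$~\cite[Section 9.4]{GR}. Using the minimal polynomial for the first assertion, we get
\begin{equation}\label{eq:kneser}
\kappa\bA^{-1}\text{ is integral},\qquad \|\bA^{-1}\|_2\le1,\qquad \bA^{-1}\mathbf 1=\tbinom kt^{-1}\mathbf 1.
\end{equation}

\begin{lem}\label{lem:gen}
Let $\mathcal A\le(\Z/\kappa\Z)^d$ be generated by a finite family $(g_x)$.
\begin{enumerate}[label=(\alph*)]
\item Some subfamily of size at most $d\log_2\kappa$ generates $\mathcal A$.
\item Suppose that $d,\kappa\le n^{O(1)}$ and that a group acts on $\mathcal A$ by automorphisms, permuting the family transitively. Then $\lceil d\ln^2n\rceil$ independent uniform members of the family generate $\mathcal A$ whp.
\end{enumerate}
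\end{lem}
\begin{proof}
For (a), each useful generator at least doubles the subgroup generated so far. For (b), it suffices to span $\mathcal A/p\mathcal A$ for each prime $p\mid\kappa$. Choose a basis of this space from the family; it has at most $d$ members. A subspace of codimension $z$ misses at least $z$ members of every image of the basis. By transitivity it misses a random $g_x$ with probability at least $z/d$. So the expected codimension after $\ell$ samples is at most $d(1-1/d)^\ell$.
\end{proof}

\paragraph{Probabilistic tools.}
We use the inequalities of Chernoff, Hoeffding and Azuma. In particular, suppose that indicators are revealed in turn, and their conditional probabilities are bounded by numbers summing to at most $\mu$. Then their sum exceeds $2\mu$ with probability at most $e^{-\mu/3}$.

\begin{lem}\label{lem:ext}
Let $J$ be a $\theta$-bounded multiset of $t$-sets, with $\theta\ge n^{-1/2}$, and let $K\ge1$. Extend its members $e$ in turn to random sets $Q_e\supseteq e$. Suppose that, given the past, each set $B$ disjoint from $e$ lies in $Q_e$ with probability at most $(K/n)^{|B|}$. Then whp each $(t-1)$-set lies in at most $(2K)^t\theta n$ of the $Q_e$.
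\end{lem}
\begin{proof}
For a $(t-1)$-set $f$ and $A\subseteq f$, at most $\theta n^{t-|A|}$ members $e$ have $e\cap f=A$. So we can take $\mu=(2K)^{t-1}\theta n$.
\end{proof}

We use the asymmetric local lemma~\cite[Chapter 19]{MR} in the following form. Suppose that each bad event depends on at most $b$ of some independent variables. If, for every variable, the probabilities of the bad events depending on it sum to at most $1/(8b)$, then all bad events can be avoided.

\section{Proof of the main result}

\subsection{Outline}

We prove a stronger statement that allows induction on $t$. Fix $r\ge\max(t,1)$. A \emph{$(t,\theta)$-obstruction} on an $n$-set $X$ is a family $\cF$ consisting of
\begin{itemize}
\item a graph $\cP$ whose components have at most $\theta n$ vertices, and
\item a $\theta$-bounded $j$-graph $\cF_j$ for each $j$ with $\max(t,1)\le j\le r$.
\end{itemize}
A set is \emph{free} if it contains no member of $\cF$.

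\begin{thm}\label{thm:robust}
For all $t\ge0$, $r\ge\max(t,1)$ and $c>0$ there is $\eta>0$ such that the following holds for large $n$ and $t<k\le n^\eta$. Let $\cF$ be a $(t,n^{-c})$-obstruction. If the $t$-graph $G$ of free $t$-sets is divisible, then $G$ has a decomposition into free $k$-sets.
\end{thm}

Theorem~\ref{thm:main}(i) is the case $\cF=\varnothing$. The nibble is not available for such large $k$. In its place we construct a decomposable $t$-graph $K_m(N)$ of size polynomial in $k$, whose copies we call \emph{pieces}. Suitably aligned pieces remain decomposable after a prescribed block is removed from their union. The decomposition of $G$ is then built in three phases.
\begin{enumerate}[label=\Roman*.]
\item Split almost all vertices into equal parts, and use induction to cover all edges that are not transversal.
\item Cover almost all remaining edges by pieces.
\item Write the leftover as a signed sum of blocks, and remove the negative blocks from the pieces.
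\end{enumerate}

Several ingredients are borrowed. Lifting a design of large index to one of index one by linear algebra goes back to Wilson~\cite{W74} and Blanchard~\cite{Bl}. There the dimension grows with the number of points; the point of Claims~\ref{cl:lift} and~\ref{cl:labels} is to keep it bounded. The masking in Claim~\ref{cl:lift} is in the spirit of secret sharing~\cite{Sh,Be}. Phase~I and the nested random sets in Claim~\ref{cl:integral} adapt the cover down argument of~\cite{GKLO}. The use of an algebraic template to absorb negative blocks is due to Keevash~\cite{K14}. The reduction modulo $\kappa$ and the splitting in Claim~\ref{cl:split} follow~\cite{K24}, and local decoding as in \eqref{eq:kneser} goes back to~\cite{W73}.

Throughout Sections~\ref{sec:pieces} and~\ref{sec:signed} we assume $k>t\ge2$.

\subsection{The pieces}\label{sec:pieces}

Let $\F=\F_q$ with $q>t$ prime. A \emph{labelling} of $B\subseteq\F$ is a map $\chi:\binom Bt\to\F^D$. It has \emph{rank at most $\rho$} if for each coordinate of $\chi$ there is a space $E$ of functions $B\to\F$, with $\dim E\le\rho$, such that this coordinate of $\chi(\{y_1,\dots,y_t\})$ is a fixed linear combination of products $\sigma_1(y_1)\cdots\sigma_t(y_t)$ with $\sigma_i\in E$. Constant labellings have rank at most $1$, and all labellings have rank at most $|B|$. Changing one value raises the rank by at most $t$.

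We partition $\F\times\F^d$ into the parts $\{y\}\times\F^d$, and write $\bar e$ for the projection of a set $e$ to $\F$.

\begin{claim}\label{cl:lift}
There are $d=d(t,\rho,D)$ and a map $\phi$ from the transversal $t$-subsets of $\F\times\F^d$ to $\F^D$ with the following property. For every $k$-set $B\subseteq\F$ and every labelling $\chi$ of $B$ of rank at most $\rho$, the $t$-graph
\[
H(B,\chi)=\{e:\ \bar e\subseteq B,\ \phi(e)=\chi(\bar e)\}
\]
is nonempty and decomposable.
\end{claim}
\begin{proof}
It suffices to treat $D=1$. For larger $D$, use a separate group of coordinates for each coordinate of the label, and combine the resulting blocks over $B$ in all possible ways.

Let $u=t+t\rho$. Name the coordinates of $\F^d$ by $z_j$ for $t<j\le u$ and $h_A$ for $A\in\binom{[u]}{t-1}$. A transversal set over a subset of $\F$ is then a choice of functions $z_j,h_A$ on that subset. Put $\nu_j(y)=y^{j-1}$ for $j\le t$, and $\nu_j=z_j$ for $j>t$. Let $g_1\wedge\dots\wedge g_t$ denote the function $\det(g_i(y_j))$, and let $\nu_I$ be the wedge of the $\nu_j$, $j\in I$, in increasing order. Thus $\nu_{[t]}$ is the Vandermonde determinant. Define the symmetric function
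\[
\phi=\nu_{[t]}^{-1}\sum_A\nu_A\wedge h_A .
\]
For fixed $z$-coordinates this is a nonzero linear form in the $h$-coordinates, as the term $A=[t-1]$ shows. So over each $t$-set it takes each value exactly $q^{td-1}$ times.

Let $\sigma_{t+1},\dots,\sigma_u$ span the functions $\sigma(y)y^i$ with $\sigma\in E$ and $0\le i<t$. The function $\chi\,\nu_{[t]}$ is alternating, and is a combination of products of the $\sigma_j$. Antisymmetrising, we write it as a fixed combination of wedges of the $\sigma_j$.

Choose polynomials $p_j$ and $f_A$ of degree less than $t$, and put $z_j=\sigma_j+p_j$. The $p_j$ and $f_A$ are combinations of $\nu_1,\dots,\nu_t$, and $\sigma_j=\nu_j-p_j$. Expanding by multilinearity gives
\[
\chi\,\nu_{[t]}-\sum_A\nu_A\wedge f_A=\sum_{|I|=t}\gamma_I\nu_I .
\]
Here the scalar $\gamma_I$ depends only on the $p_j$ and on those $f_A$ with $A\subset I$ and $I\setminus A\subseteq[t]$. For fixed $p_j$, the scalar $\gamma_{[t]}$ is a nonconstant affine function of the $f_A$. So exactly $q^{td-1}$ choices have $\gamma_{[t]}=0$. For each such choice put
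\[
h_A=f_A+\sum_{j>\max(A\cup[t])}\gamma_{A\cup\{j\}}\,\nu_j .
\]
Every $I\ne[t]$ arises exactly once as such a set $A\cup\{j\}$. Hence $\sum_A\nu_A\wedge h_A=\chi\,\nu_{[t]}$, and we obtain a block over $B$ whose $t$-subsets all lie in $H(B,\chi)$.

The restriction of this block to any $t$-set $T\subseteq B$ determines the choice. First, the $z_j|_T$ determine the $p_j$. Next, $h_A-f_A$ depends only on the $p_j$ and on polynomials $f_{A'}$ with $|A'\setminus[t]|=|A\setminus[t]|+1$. So the $f_A$ are determined by downward induction on $|A\setminus[t]|$. Thus our $q^{td-1}$ blocks cover each edge of $H(B,\chi)$ over $T$ exactly once.
\end{proof}

We next find labelled blocks to lift. In the rest of this subsection $m\ge k^{C_0}$, where $C_0=C_0(t)$ is sufficiently large.

\begin{claim}\label{cl:multi}
A divisible $t$-vector $J$ on $m$ vertices is decomposable if all its entries are $(1\pm m^{-1/10})\mu$ for some $\mu\ge m^{t+3}$.
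\end{claim}
\begin{proof}
By Lemmas~\ref{lem:partite} and~\ref{lem:gen}(a), $J\equiv\partial\Phi_0\pmod\kappa$ for some $\Phi_0\ge0$ of total weight at most $\kappa m^t\log_2\kappa\le m^{t+1}$. By Chernoff's inequality we can choose $m^{t+1}$ sets $Z$ of size $k+t$ so that each $t$-set lies in $(1\pm m^{-1/10})b$ of them, for some $b\in[m,m^2]$. Share each entry of $(J-\partial\Phi_0)/\kappa$ as evenly as possible among the sets $Z$ containing it. Then $J-\partial\Phi_0=\sum_Z\kappa J_Z$, where $J_Z$ is a $t$-vector on $Z$ with entries $(1\pm4m^{-1/10})\mu'$ and $\mu'=\mu/(\kappa b)$. By \eqref{eq:kneser}, $\kappa\bA^{-1}J_Z$ is integral with entries at least
\[
\kappa\mu'\Big(\tbinom kt^{-1}-4m^{-1/10}\tbinom{k+t}t^{1/2}\Big)>0. \qedhere
\]
\end{proof}

Suppose now that $K_m$ is divisible. Take a prime $q\in[m,m+m^{2/3}]$ and an $m$-set $Y\subseteq\F$. Put $D=t+4$ and $\lambda=q^D$.

\begin{claim}\label{cl:labels}
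There are $\rho=\rho(t)$ and a set $\Lambda_0\subset\F^D$ of $\kappa$ labels with the following property. Let $P=\varnothing$, or $P=\{T_0\}\times\Lambda_0$ for some $T_0\in\binom Yt$. Then there is a collection of $k$-sets $B\subseteq Y$, with labellings $\chi$ of rank at most $\rho$, such that the pairs $(T,\chi(T))$ with $T\in\binom Bt$ run exactly once through $\big(\binom Yt\times\F^D\big)\setminus P$.
\end{claim}
\begin{proof}
Write $\F^D=\F^4\times\F^t$. Split $\F^4=\Sigma\cup\Sigma'$ with $|\Sigma'|=\lfloor q^4/(2k^t)\rfloor$, and take $\Lambda_0\subset\Sigma'\times\F^t$. Let $J_0=\lambda K_m$ if $P=\varnothing$, and $J_0=\lambda K_m-\kappa T_0$ otherwise. This vector is divisible.

If $k$ is at most a constant $k_0(t)$, decompose $J_0$ by Claim~\ref{cl:multi} and distribute the labels arbitrarily. The ranks are at most $k_0$. So assume that $k$ is large compared with a large constant $R=R(t)$.

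\emph{Step 1: packing the types.} Let $a=\lfloor(k-t)/R\rfloor$. Partition $[k]$ into colour classes $S_0,\dots,S_R$, with $|S_i|=a$ for $i\ge1$ and hence $t\le|S_0|\le a$. Fix a $t$-set $S^*\subseteq S_0$. The \emph{type} of a $t$-set is the multiset of its colours. Let $H_\tau$ be the $t$-graph of sets of type $\tau$ other than $S^*$. It has at most $ta$ vertices. Call $\tau$ \emph{rainbow} if it consists of $t$ distinct nonzero colours, in which case $H_\tau=K_t(a)$. Put
\[
\ell_0=\Big\lfloor(1-m^{-1/8})\lambda\Big/t!\tbinom kt\Big\rfloor .
\]
For each $w\in\Sigma$ take a copy of the complete $t$-graph on $\F$, called a \emph{slice}. We pack $\ell_0$ copies of every $H_\tau$ into the slices, edge-disjointly.

Take a prime $b\in[q/(2ta),q/(ta)]$. A slice has room for the $b$-fold blow-up of any one $H_\tau$, and so for $b^t$ copies of it. A type therefore needs $\lceil\ell_0/b^t\rceil=O(R^{-t})q^4$ slices. There are $O(R^{t-1})$ non-rainbow types, and both implicit constants are independent of $R$. So for large $R$ we can pack all non-rainbow types in this way.

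In each slice, cut every class of the blow-up, and also the set of remaining vertices, into chunks of size $a$. At most $k^2$ vertices are left over. Any $t$ chunks span a copy of $K_t(a)$ that is either contained in the blow-up or edge-disjoint from it. The copies of the second kind have, in total, at least
\[
\big(1-O(k^2/q)\big)\big(1-\tfrac12k^{-t}\big)\frac{\lambda}{t!}-\ell_0\sum_{\tau\text{ not rainbow}}|H_\tau|-O(q^t)
\]
edges. Since $\ell_0\sum_\tau|H_\tau|=\ell_0(\binom kt-1)\le(1-k^{-t})\lambda/t!$, they suffice for the rainbow types. Let the $\ell$-th copy of $H_\tau$ lie in slice $w_{\ell,\tau}$ and be given by the injection $u_{\ell,\tau}$.

\emph{Step 2: most of the blocks.} View $[k]$ as a subset of $\F$, and take independent random permutations $\pi_1,\dots,\pi_{\ell_0}$ of $\F$. For each $\ell$ and each polynomial $f$ of degree less than $t$, consider $g=\pi_\ell\circ f:[k]\to\F$. If $g$ is injective with image in $Y$, take the block $g([k])$. Call $g(S^*)$ its \emph{spare} set, and leave this set unlabelled for now. For any other $t$-set $S\subset[k]$, of type $\tau$, put
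\[
\chi(g(S))=\Big(w_{\ell,\tau},\ \Big(\sum_{x\in S}u_{\ell,\tau}(x)\,g(x)^j\Big)_{0\le j<t}\Big).
\]
Each coordinate of $\chi$ is a combination of products of the indicators of the sets $g(S_i)$ and of their multiples by $u_{\ell,\tau}(g^{-1}(y))y^j$. So $\chi$ has rank $O(1)$, whatever label the spare set later receives.

The labels given to a $t$-set $T$ are distinct. Indeed, the label determines the slice and, by Vandermonde, the function $u_{\ell,\tau}\circ g^{-1}$ on $T$. The image of this function is an edge of the slice, which determines $\ell$ and $\tau$. Hence we know $g^{-1}$ on $T$, and so we know $f$.

Fix $T$ and $\ell$. Each of the $t!\binom kt$ injections $\iota:T\to[k]$ determines one $f$ for which $g\circ\iota$ is the identity. This $f$ is uniform among the polynomials injective on $\iota(T)$, so it fails to be injective on $[k]$ with probability at most $k^2/q$. If it is injective, each other value of $g$ is uniform in $\F\setminus T$. So $f$ is rejected with probability at most $k^2/q+2km^{-1/3}\le m^{-1/4}$. By Hoeffding's inequality over $\ell$, we can fix the $\pi_\ell$ so that for every $T$ at most a $2m^{-1/4}$ fraction of the pairs $(\ell,\iota)$ is rejected.

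\emph{Step 3: completion.} Subtracting these blocks from $J_0$ leaves a divisible vector with entries $(1\pm m^{-1/10})m^{-1/8}\lambda$. Decompose it by Claim~\ref{cl:multi}. Each new block shares a $t$-set with at most $2k^tm^{-1/8}\lambda<|\Sigma'|q^t-\kappa$ other new blocks. So we can greedily give the new blocks constant labellings from $(\Sigma'\times\F^t)\setminus\Lambda_0$, distinct for blocks that share a $t$-set.

Each $T$ now lies in exactly as many blocks as it has permitted labels, and the labels it has received are distinct and permitted. Give its unused labels to the blocks in which it is the spare set.
\end{proof}

\begin{claim}\label{cl:piece}
There is $C_1=C_1(t)$ such that if $m\ge k^{C_1}$ and $K_m$ is divisible, then some $N\le m^{C_1}$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $K_m(N)$ is decomposable.
\item Let $V_1,\dots,V_k$ be disjoint $N$-sets, and let $Q$ consist of one vertex from each. For each $T\in\binom{[k]}t$ let $\Pi_T$ be a copy of $K_m(N)$ whose parts include the $V_i$ with $i\in T$. Then $\sum_T\Pi_T-\partial Q$ has a decomposition in which every block is transversal either in some $\Pi_T$ or to $V_1,\dots,V_k$.
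\end{enumerate}
\end{claim}
\begin{proof}
Take $N=q^d$. For the collection in Claim~\ref{cl:labels} with $P=\varnothing$, the $t$-graphs $H(B,\chi)$ partition the copy of $K_m(N)$ on $Y\times\F^d$. So (a) follows from Claim~\ref{cl:lift}.

For (b), identify $[k]$ with a subset $B$ of $Y$. Let $\Gamma$ be the union of the $H(B,\chi)$ over the constant labellings $\chi$ with value in $\Lambda_0$. By Claim~\ref{cl:lift} it is nonempty and decomposable. Identify each $V_i$ with $\{i\}\times\F^d$ so that $Q$ is a block of this decomposition. For each $T$, extend this to an identification of $\Pi_T$ with the copy of $K_m(N)$ on $Y\times\F^d$. Let $\Gamma_T$ be the set of edges of $\Gamma$ over $T$. Claim~\ref{cl:labels} with $P=\{T\}\times\Lambda_0$, together with Claim~\ref{cl:lift}, decomposes $\Pi_T-\Gamma_T$. Finally,
\[
\sum_T\Pi_T-\partial Q=(\Gamma-\partial Q)+\sum_T(\Pi_T-\Gamma_T).\qedhere
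\]
\end{proof}

\subsection{Signed decompositions}\label{sec:signed}

\begin{claim}\label{cl:integral}
For every $c>0$ there is $c'>0$ such that the following holds for large $n$ and $k\le n^{c'}$. Let an $n$-set $X$ be split into $M$ equal parts, with $4k\le M\le n^{1/4}$. Let $L$ be a divisible $n^{-c}$-bounded $t$-graph of transversal sets. Then $L=\partial\Phi$, where $\Phi$ is an integer combination of transversal $k$-sets with load at most $n^{1-c'}$ on every $(t-1)$-set.
\end{claim}
\begin{proof}
Let $\varepsilon=n^{-c_0}$ and define
\[
\beta_0=1,\qquad\gamma_a=\varepsilon\beta_a^t,\qquad\beta_{a+1}=\beta_a(\gamma_a/2)^{2^t}.
\]
Choose the constant $c_0>0$ so small that $\gamma_t\ge\max(n^{-c},n^{-1/(4t)})$. Add a disjoint copy $X^\circ$ of $X$, placing each new vertex in the part of its original.

\emph{Random sets.} We treat the transversal sets $A\subseteq X$ of size $a=0,1,\dots,t$ in order of size, making independent choices for sets of the same size. Let $I_A$ consist of the vertices of $X^\circ$ that lie in parts missed by $A$ and belong to $U_{A'}$ for every $A'\subsetneq A$. If $a<t$, form $U_A$ by choosing $\lceil\gamma_an/M\rceil$ random vertices of $I_A$ in each part missed by $A$.

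Whp $I_A$ has at least $\beta_an/M$ vertices in each such part. To see this, intersect the sets $U_{A'}$ in order of $|A'|$. Each is a random subset, of density at least $\gamma_{|A'|}$, of a set containing the current intersection. So whp it keeps at least a $\gamma_{|A'|}/2$ fraction of that intersection in each part.

For $a<t$, let $\cG_A$ consist of $\lceil|U_A|^{t-a}\ln^2n\rceil$ independent uniform transversal $(k-a)$-subsets of $U_A$. These subsets of $U_A$ form a single orbit under permutations that preserve the partition. By Lemmas~\ref{lem:partite} and~\ref{lem:gen}(b), whp the following holds: every $(k-a)$-divisible combination of transversal $(t-a)$-subsets of $U_A$ is congruent modulo $\kappa$ to a combination of the cliques on the members of $\cG_A$.

For $A\in L$, let $\cG_A$ consist of one transversal $(k-t)$-subset of $I_A$, obtained by choosing first its parts and then its vertices uniformly. Let $\cG$ be the family of all the sets $A\cup B$ with $B\in\cG_A$.

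\emph{The load of $\cG$.} Fix a $(t-1)$-set $A_0\cup B_0$ with $A_0\subseteq X$ and $B_0\subseteq X^\circ$. Put $a_0=|A_0|$ and $b=|B_0|=t-1-a_0$. For $a<t$, a member of $\cG_A$ contains $B_0$ with probability at most $(k/|U_A|)^b$, and only if $B_0\subseteq U_A$.
\begin{itemize}
\item The set $A=A_0$ contributes $O(k^t\gamma_{a_0}n\ln^2n)$ to the expected load.
\item For $a_0<a<t$, whp at most $2n^{a-a_0}(2\gamma_a/\beta_a)^b$ sets $A\supset A_0$ of size $a$ have $B_0\subseteq U_A$. Given the $U_A$, they contribute $O(k^t\gamma_a\beta_a^{-t}n\ln^2n)$.
\item The sets $A\in L$ contribute at most $n^{t-a_0-c}(2k/(\beta_tn))^b\le(2k)^t\varepsilon n$.
\end{itemize}
By Chernoff's inequality we can fix all choices so that $\cG$ has load $O(k^t\varepsilon n\ln^2n)$ on every $(t-1)$-set.

\emph{Reduction modulo $\kappa$.} For each $A\in L$, subtract from $L$ the clique on $A\cup B$, where $\cG_A=\{B\}$. The result is divisible, and is supported on transversal sets $A\cup B'$ with $|A|<t$ and $B'\subseteq U_A$. We maintain these two properties while treating the sets $A$ in decreasing order of size.

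When $A$ is reached, its link is divisible and supported in $U_A$. Subtract cliques on the sets $A\cup B$, $B\in\cG_A$, with coefficients in $[0,\kappa)$, to make this link zero modulo $\kappa$. Then set the link to zero, which preserves divisibility. The other entries affected are on sets $A'\cup B'$ with $A'\subsetneq A$ and $B'\subseteq U_A\subseteq U_{A'}$, as required. After treating $A=\varnothing$ we have $L\equiv\partial\Phi_0\pmod\kappa$, with $\Phi_0$ supported on $\cG$ and with load at most $\kappa$ times that of $\cG$.

Identify $X^\circ$ with $X$. Transversal $k$-sets remain transversal $k$-sets, and the maximum load grows by a factor of at most $2^t$. Now $L-\partial\Phi_0=\kappa J$, where $J$ is $k^{O(1)}\varepsilon\ln^2n$-bounded. Extend each edge $e$ of $J$, counted with multiplicity and sign, to a random transversal $(k+t)$-set. Inside this set, use \eqref{eq:kneser} to write $\kappa e$ as a combination of $k^{O(1)}$ cliques with coefficients at most $\kappa$ in absolute value. By Lemma~\ref{lem:ext}, whp the resulting $\Phi$ has load $k^{O(1)}\varepsilon n\ln^2n$. This is at most $n^{1-c'}$ for small $c'$.
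\end{proof}

In the next claim, the sets of $\Phi$ are counted with multiplicity, and the \emph{trace} of a set is its intersection with $X$.

\begin{claim}\label{cl:split}
Let $L=\partial\Phi$ be a $t$-graph on $X$, where $\Phi$ is an integer combination of $k$-sets. There are a set $W$ of new vertices and families $\cQ^+,\cQ^-$ of $k$-subsets of $X\cup W$ such that $L=\partial\cQ^+-\partial\cQ^-$ and the following hold.
\begin{enumerate}[label=(\alph*)]
\item No $t$-set lies in two members of $\cQ^-$.
\item Every trace has fewer than $t$ vertices, except that the trace of a member of $\cQ^+$ may be an edge of $L$.
\item Each member can be assigned to a set of $\Phi$ containing its trace, with $k^{O(1)}$ members assigned to each set.
\item Each $w\in W$ lies in $k^{O(1)}$ members, and their traces all lie in one set of $\Phi$.
\end{enumerate}
\end{claim}
\begin{proof}
Fix a prime $p\in[k,2k]$. To \emph{split} a signed $k$-set $Q$, add new vertices to form a copy of $K_k(p)$ in which $Q$ is the graph of the zero polynomial. Replace $Q$ by the graphs of the monic polynomials of degree $t$, with the sign of $Q$, and the graphs of the nonzero polynomials of degree less than $t$, with the opposite sign. This preserves $\partial$. Each new $t$-set is covered once with each sign. Each $t$-set $e\subset Q$ is covered by one replacement, which has the sign of $Q$ and meets $Q$ exactly in $e$. All other replacements meet $Q$ in fewer than $t$ vertices.

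Split every set of $\Phi$. For each $t$-set $e\subseteq X$, pair every negative set containing $e$ with a different positive one. One positive set remains if $e\in L$, and none otherwise. The two sets in a pair meet exactly in $e$, and $e$ is their trace.

Split both sets of each pair again. This gives a positive set $Q'\supset e$ and a negative set $Q''\supset e$. Identify the new vertices $Q'\setminus e$ with the new vertices $Q''\setminus e$, and cancel $Q'$ against $Q''$. The only $t$-sets merged are the subsets of $Q'$ with those of $Q''$. Each of them other than $e$ is afterwards again covered once with each sign. The remaining sets from these two splittings have traces properly contained in $e$. This gives (a) and (b), and (c) and (d) follow from the construction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:robust}}

For $t=0$ we need one free $k$-set, which can be found greedily. Let $t=1$. A random $k$-set of free vertices through a given free vertex fails to be free with probability $O(k^rn^{-c})<1/k$. By a theorem of Daykin and H\"aggkvist~\cite{DH}, a $k$-graph has a perfect matching if $k$ divides its order and each vertex lies in more than a $1-1/k$ fraction of the possible edges. This settles $t=1$.

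Let $t\ge2$ and assume the theorem for smaller $t$. Put $\alpha=\min\{c/3,\,1/(4C_1+4)\}$. We take $\eta$ small enough that every factor $k^{O(1)}$ below is negligible against the fixed powers of $n$ that occur.

Choose $m$ with $k^{C_1}\le m\le k^{O(1)}$ and $K_m$ divisible, and let $N=k^{O(1)}$ be given by Claim~\ref{cl:piece}. Choose $M\in[n^\alpha,2n^\alpha]$ with $K_M$ being $m$-divisible. By Claim~\ref{cl:piece}(a) with block size $m$, some $K_M(N')$ with $N'\le M^{C_1}$ decomposes into $m$-sets. Note that $MNN'\le n^{1/2}$. Let $p$ be the largest prime with $pNN'\le n/M-n^{1-c}$.

List $X$ so that the components of $\cP$ are intervals. Cut out $M$ successive \emph{parts} of size $pNN'$, skipping to the end of the current component after each one. Let $X'$ be the union of the parts, and $Z=X\setminus X'$. Every pair of $\cP$ inside $X'$ lies within a part, and
\[
|Z|\le Mn^{1-c}+O(MNN'p^{2/3})\le2n/M .
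\]

\paragraph{Phase I.}
We treat in turn the singletons of $Z$, and then all pairs that lie within a part. To treat $S$ is to cover all uncovered edges of $G$ containing $S$ by blocks containing $S$. The $t$-subsets of these blocks that do not contain $S$ are added to the \emph{spill}. We stop if the spill ceases to be $n^{-\alpha/2}$-bounded.

Call the members of the $\cF_j$ and of the spill \emph{forbidden}. Let $\cF'$ consist of $\cP$, the forbidden sets, and the sets already treated. The uncovered edges are exactly the $\cF'$-free $t$-sets, and they form a divisible $t$-graph.

If $S$ is not $\cF'$-free, there is nothing to do. Otherwise let $X_S$ consist of the vertices outside $S$ that are not treated singletons and do not form, with a vertex of $S$, a treated pair or a pair of $\cP$. Then $|X_S|\ge n/2$. On $X_S$ take the obstruction consisting of the treated pairs, the pairs of $\cP$, and the sets $F\setminus S$ with $F$ forbidden. Its graph has components of size at most $n/M$. Its other members have size at least $\max(t-|S|,1)$, and come from links of bounded hypergraphs. So it is a $(t-|S|,n^{-\alpha/3})$-obstruction.

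The free sets of this obstruction are exactly the sets $B$ for which $B\cup S$ is $\cF'$-free. By induction, the link of $S$ in the uncovered $t$-graph decomposes into free $(k-|S|)$-sets. Adding $S$ to them gives the required blocks.

If $S$ is a pair, we make this choice randomly. Find $\lceil n^{1-\alpha/4}\rceil$ decompositions of the link one after another, each time adding to the obstruction all $(t-1)$-subsets of the sets used before. This does not change the link, and keeps a $(t-2,n^{-\alpha/5})$-obstruction. Then use one of these decompositions chosen uniformly.

Fix a $(t-1)$-set $f$. Treating $S$ adds to the spill through $f$ only if $S\not\subseteq f$. In that case $|f\setminus S|\ge t-|S|$, so at most one of the new blocks contains $f$, and the load on $f$ grows by at most $k$. There are $O(n/M)$ singletons and pairs meeting $f$ to treat. Each of the at most $n^2/M$ other pairs produces a block through $f$ with conditional probability at most $n^{\alpha/4-1}$. So whp all loads stay $O(kn^{1-3\alpha/4})$, and the process does not stop.

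We are left with a divisible $t$-graph $G'$ on $X'$. Its edges are the transversal $t$-sets that are not forbidden. Call a subset of $X'$ \emph{good} if it is transversal and contains no forbidden set. Good sets are free, so it suffices to decompose $G'$ into good blocks.

\paragraph{Phase II.}
Split each part into $b=pN'$ \emph{fibres} of size $N$. The $t$-graph $K_M(b)$ on the set of fibres decomposes into $m$-sets, since it is the $p$-fold blow-up of $K_M(N')$. Apply to such a decomposition a uniformly random automorphism of $K_M(b)$. Each $m$-set of fibres spans a copy of $K_m(N)$, called a piece. The pieces partition the transversal $t$-subsets of $X'$.

Call a transversal set \emph{dirty} if it meets exactly the same fibres as some transversal forbidden set. For each $j$, the dirty $j$-sets form a $k^{O(1)}n^{-\alpha/2}$-bounded $j$-graph, which is empty unless $t\le j\le r$. A piece is \emph{dead} if its vertex set contains a dirty set, and \emph{live} otherwise. Live pieces lie in $G'$ and decompose into good blocks.

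Fix a transversal $(t-1)$-set $f$, and condition on the preimages of its fibres. The pieces through $f$ partition the fibres in the parts missed by $f$. Each of them is uniformly distributed among the transversal $m$-sets of fibres covering $f$. Since a dirty set has a vertex outside the fibres of $f$, each is dead with probability $k^{O(1)}n^{-\alpha/2}$.

Expose first the permutation of the parts, and then the permutations inside the parts, one value at a time. Transposing two parts changes the number of dead pieces through $f$ by at most $2b$. Transposing two fibres changes it by at most $2$. By Azuma's inequality, this number exceeds its mean by $M^{2/3}b$ with probability at most $\exp(-M^{1/3}/16)$.

So we can fix the pieces so that the union of the dead ones is $k^{O(1)}n^{-\alpha/3}$-bounded. Let $L$ be $G'$ minus the live pieces. Then $L$ is divisible and $|X'|^{-\alpha/4}$-bounded on $X'$.

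\paragraph{Phase III.}
Apply Claim~\ref{cl:integral} to $L$ on $X'$, obtaining $\Phi$ with load at most $n^{1-c'}$, where $c'>0$ does not depend on $\eta$. Then apply Claim~\ref{cl:split}. Map the vertices of $W$ to independent uniform vertices of $X'$, keeping $X'$ fixed. Call the $t$-subsets of members of $\cQ^-$ \emph{negative edges}; each contains a vertex of $W$. The bad events are as follows.
\begin{enumerate}[label=(\arabic*)]
\item A pair that meets $W$ and lies in a member of $\cQ^\pm$ is mapped into one part.
\item A set of size at most $r$ that meets $W$ and lies in a member of $\cQ^\pm$ is mapped bijectively onto a dirty set.
\item A negative edge is mapped onto an edge of a dead piece.
\item Two distinct negative edges are mapped onto edges of the same piece.
\end{enumerate}

Each event depends on at most $2r$ vertices of $W$. Fix $w\in W$. By Claim~\ref{cl:split}(d), it is involved in $k^{O(1)}$ events of the first three kinds. Exposing $w$ last shows that each has probability $O(n^{-\alpha/4})$.

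For (4), fix one of the $k^{O(1)}$ negative edges $e_1\ni w$. First consider the negative edges $e_2$ that share no vertex of $W$ with $e_1$, and condition on the image of $e_1$. Its piece has $k^{O(1)}$ edges $e$. For $A\subsetneq e$, Claim~\ref{cl:split}(c) shows that at most $k^{O(1)}n^{t-|A|-c'}$ negative edges have trace $A$. Each is mapped onto $e$ with probability $O(n^{|A|-t})$. So these events have total probability $k^{O(1)}n^{-c'}$.

There remain $k^{O(1)}$ negative edges $e_2$ that share some $w'\in W$ with $e_1$. If a vertex of $W$ lies in just one of $e_1,e_2$, it must be mapped into the piece of the other. This has probability at most $mN/|X'|$. Otherwise take $x\in e_2\setminus e_1$, so that $x\in X'$. By Claim~\ref{cl:split}(d), the union of the two traces is transversal. So if the event occurs, $(e_1\setminus\{w'\})\cup\{x\}$ is also mapped onto an edge of the common piece. The piece is then determined before $w'$ is exposed, and the probability is again at most $mN/|X'|$.

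The bad events involving $w$ thus have total probability $o(1)$, and the local lemma gives a map that avoids all bad events. Replace $\cQ^\pm$ by their images. The map is injective on every member, so still $L=\partial\cQ^+-\partial\cQ^-$. By Claim~\ref{cl:split}(b), the members of $\cQ^+$ are good, and the members of $\cQ^-$ contain no dirty set. Hence every transversal set within the fibres of a member of $\cQ^-$ is good. The negative edges $e$ lie in distinct live pieces $\Pi_e$. Therefore
\[
G'=\partial\cQ^++\sum_{Q\in\cQ^-}\Big(\sum_{e\in\binom Qt}\Pi_e-\partial Q\Big)+\sum_{\text{other live }\Pi}\Pi .
\]
By Claim~\ref{cl:piece}, every term on the right decomposes into good blocks. \qed

\subsection{When divisibility fails}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We first find a small nonnegative $t$-vector $J$ with $K_n-J$ divisible.

Choose $v$ with $t<v\le t+t!\,\kappa^2$ as follows. We require $v\equiv n\pmod{t!\,\kappa}$. Let $p\mid\kappa$ be prime, and let $p^a$ exactly divide $t!\,\kappa$. At most one $j\in\{0,\dots,t-1\}$ has $p^a\mid n-j$. If there is one, we also require $v\equiv j+p^a\pmod{p^{a+1}}$.

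For every prime $p\mid\kappa$ and every $j<t$, the power of $p$ in $v-j$ is now at most that in $n-j$. Hence $\mu K_n$ is $v$-divisible for some $\mu$ coprime to $\kappa$. By Lemma~\ref{lem:partite}, it is an integer combination of $v$-cliques.

Work in the quotient of the group of $t$-vectors by the $k$-divisible ones, which is annihilated by $\kappa$. There $K_n$ lies in the subgroup $\mathcal A$ generated by the $v$-cliques. Since $\binom{v-i}{t-i}\equiv\binom{n-i}{t-i}\pmod\kappa$, a $v$-clique satisfies the divisibility conditions on all sets of size greater than $s$. So the degrees of the sets of size at most $s$ embed $\mathcal A$ in $(\Z/\kappa\Z)^d$, with $d\le tn^s$.

By Lemma~\ref{lem:gen}(b), whp $\lceil d\ln^2n\rceil$ random $v$-cliques generate $\mathcal A$. Since $s\le t-1$, whp each $(t-1)$-set lies in $O(v^t\ln^2n)$ of them. By Lemma~\ref{lem:gen}(a), the class of $K_n$ is a combination $J$ of at most $d\log_2\kappa$ of them, with coefficients in $[0,\kappa)$. Thus $K_n-J$ is divisible, $J$ has total weight $k^{O(1)}n^s$, and $J$ is $n^{-1/2}$-bounded when $C$ is large.

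As in the second phase of~\cite{FHKS}, we now extend $t$-sets to blocks. For each $e\in J$ in turn, counted with multiplicity, choose a $k$-set $Q_e\supset e$ uniformly among those for which $\partial Q_e-e$ is disjoint from all earlier such $t$-graphs. While the union of these $t$-graphs is $n^{-1/4}$-bounded, at least half of all extensions of $e$ qualify. So Lemma~\ref{lem:ext} applies with $K=4k$. Whp the process ends with a $k^{O(1)}n^{-1/2}$-bounded $t$-graph $E=\sum_e(\partial Q_e-e)$.

Repeat the process with $E$ in place of $J$. This gives blocks $Q'_e$ for $e\in E$, and an $n^{-1/4}$-bounded $t$-graph $H=\sum_{e\in E}(\partial Q'_e-e)$. The $t$-graph
\[
K_n-H=(K_n-J)+(J+E)-(E+H)
\]
is divisible, so it is decomposable by Theorem~\ref{thm:robust} with $\cF_t=H$. Adding the blocks $Q'_e$ gives a decomposition of $K_n+E$. No block is repeated, since each $Q'_e$ contains at least two edges of $H$, and the $t$-graphs $\partial Q'_e-e$ are disjoint. The $t$-sets covered twice are the edges of $E$, and $|E|\le k^{O(1)}n^s$. Taking $C$ large completes the proof.
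\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Passing to the link of a $(t-2)$-set, it suffices to show that $k-1\le3\sqrt n$ when $t=2$. Let there be $b$ blocks, so that $b\ge n^2/k^2\ge100$. Let $\mathbf N$ be the $n\times b$ incidence matrix, and put $\mathbf S=\mathbf N\mathbf N^{\mathsf T}-\frac32\mathbf 1\mathbf 1^{\mathsf T}$.

This symmetric matrix has rank at most $b+1$ and trace $bk-\frac32n\ge0.85\,bk$. Its off-diagonal entries are $\pm\frac12$, and its diagonal entries lie in $[0,2n/(k-1)]$. By the Cauchy--Schwarz inequality for its eigenvalues,
\[
0.7\,n^2\le\frac{(0.85\,bk)^2}{b+1}\le\operatorname{tr}\mathbf S^2\le\frac{n^2}4+\frac{4n^3}{(k-1)^2}.
\]
Hence $(k-1)^2\le9n$.
\end{proof}

\end{document}
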